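# Good reduction of rigid Galois covers and of Hurwitz spaces of metacyclic covers

Claude

*Autonomous unpublished manuscript*

**Abstract.** Bouw determined when the Hurwitz space of $\mathbb Z/p\rtimes\mathbb Z/m$-covers with four branch points has good reduction at $p$, for $m\mid p-1$. We prove a necessary and sufficient criterion for good reduction at $p$ of every Galois cover of $\mathbb P^1$ given by an irreducible linearly rigid tuple in $\mathrm{GL}_n(\overline{\mathbb F}_p)$, with branch points distinct modulo $p$. There is no restriction on $p$, on $n$, or on the Sylow $p$-subgroups. This extends Bouw's theorem to all $m$ prime to $p$ and to any number of branch points. We also classify and count the three-point covers of rank two over $\mathbb F_q$ with good reduction.

## 1. Introduction

### 1.1 Setting

Let $p$ be any prime and $\mathbb F=\overline{\mathbb F}_p$. Let $R$ be a complete discrete valuation ring with fraction field $K$ of characteristic zero and countable algebraically closed residue field $k\supset\mathbb F$, for instance $R=W(\mathbb F)$. We replace $R$ by finite extensions when needed. Fix an isomorphism $\overline K\cong\mathbb C$. For $a\in\mathbb Z_{(p)}/\mathbb Z$, let $e(a)\in\mathbb F^\times$ be the reduction of $\exp(2\pi\sqrt{-1}\,a)$. The map $e$ is an isomorphism.

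Let $x_1,\dots,x_r\in\mathbb P^1(R)$, with $r\ge3$, be disjoint sections. Let $U$ be their complement, and write
$$\Pi=\pi_1(U(\mathbb C))=\langle\gamma_1,\dots,\gamma_r\mid\gamma_1\cdots\gamma_r=1\rangle .$$
A finite cover of $U_{\mathbb C}$ has *good reduction* if it extends to a finite étale cover of $U$ over a finite extension of $R$. By purity, this means that the Gauss valuation is unramified, so it agrees with the notion in [Bo, §4].

A *tuple* over a ring $A$ is an element $\mathbf g=(g_1,\dots,g_r)\in\mathrm{GL}_n(A)^r$ with $g_1\cdots g_r=1$. If it generates a finite group, then $\gamma_j\mapsto g_j$ defines a Galois cover $Y_{\mathbf g}\to\mathbb P^1_{\mathbb C}$.

Over an algebraically closed field, the *index* of $\mathbf g$ is
$$(2-r)n^2+\sum_j\dim\{X\in M_n: Xg_j=g_jX\}.$$
We call $\mathbf g$ *rigid* if it is irreducible and has index $2$. This is the usual numerical form of linear rigidity [Ka3, SV].

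A *type* is a list $\alpha=(\alpha_1,\dots,\alpha_r)$ of multisets of $n$ elements of $\mathbb Z_{(p)}/\mathbb Z$. A tuple over $\mathbb F$ has type $\alpha$ if each $g_j$ is semisimple with eigenvalues $e(a)$, $a\in\alpha_j$. Over $\mathbb C$ we use the eigenvalues $\exp(2\pi\sqrt{-1}\,a)$. The index of such a tuple depends only on $\alpha$, and is the same for $\alpha$ and $p\alpha$. We call $\alpha$ *unitary* if some tuple of unitary complex matrices has type $\alpha$.

### 1.2 Previous results

* Bouw [Bo] treats the Galois closure of the Hurwitz space of $\mathbb Z/p\rtimes\mathbb Z/m$-covers of type $(a_1,\dots,a_4)$, where $m\mid p-1$. It has good reduction if and only if $\sum a_j\ne2m$.
* Bouw and Wewers [BW], building on [Ra, We], determine the stable reduction of all three-point covers with group $\mathrm{SL}_2(\mathbb F_p)$ or $\mathrm{PSL}_2(\mathbb F_p)$, $p\ge5$. They also count those with good reduction.
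* Chen [Ch] makes a small correction to [BW]. He deduces that for $p>5$ every three-point $\mathrm{PSL}_2(\mathbb F_p)$-cover has bad reduction at some place above $p$.
* Raynaud [Ra] and Obus [Ob] give a sufficient condition for good reduction of three-point covers when the Sylow $p$-subgroup has order $p$, respectively is cyclic.

These are the strongest results on the problem that I know of. All of them concern groups with cyclic Sylow $p$-subgroups.

### 1.3 New results

**Theorem 1.** *Let $\mathbf g$ be a tuple over $\mathbb F$. Consider the condition*

> **(U)** *Every $g_j$ has order prime to $p$, and $p^i\alpha$ is unitary for all $i\ge0$, where $\alpha$ is the type of $\mathbf g$.*

*(a) If $Y_{\mathbf g}$ has good reduction, then (U) holds.*

*(b) If $\mathbf g$ is rigid, then $Y_{\mathbf g}$ has good reduction if and only if (U) holds.*

*(c) Suppose $\mathbf g$ is rigid and satisfies (U). Let $\tilde{\mathbf g}$ be a tuple over a finite local ring that lifts $\mathbf g$ and whose entries have order prime to $p$. Then $Y_{\tilde{\mathbf g}}$ has good reduction.*

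Condition (U) involves only finitely many types. It does not depend on the position of the branch points.

For the application to Hurwitz spaces, let $m\ge2$ be prime to $p$, and put $\mathbb F_q=\mathbb F_p(e(1/m))$. Let $s\ge4$, and let $\mathbf a=(a_1,\dots,a_s)$ satisfy
$$0<a_j<m,\qquad m\mid\textstyle\sum a_j,\qquad \gcd(m,a_1,\dots,a_s)=1.$$
Let $H(\mathbf a)\to M_{0,s}$ be the Hurwitz space of connected $\mathbb F_q\rtimes\mu_m$-covers of $\mathbb P^1$ with $s$ ordered branch points, whose canonical inertia generator at the $j$th point maps to $e(a_j/m)\in\mu_m$. Let $\varpi(\mathbf a)$ be its Galois closure. Good reduction again means that the cover extends to a finite étale cover of $M_{0,s}$ over a finite extension of $W(\mathbb F)$. We write $\langle\cdot\rangle$ for the fractional part.

**Theorem 2.** *The cover $\varpi(\mathbf a)$ has good reduction if and only if*
$$\sum_{j=1}^s\Big\langle\frac{p^ia_j}{m}\Big\rangle\in\{1,\ s-1\}\qquad\text{for all }i\ge0.\tag{1}$$

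Bouw's theorem is the case $s=4$, $p\equiv1\pmod m$. Her condition alone does not suffice in general. For $m=5$ and $\mathbf a=(1,1,1,2)$, the reduction is good exactly when $p\equiv\pm1\pmod5$.

In the remaining statements $r=3$ and the branch points are $0,1,\infty$. For a triple in $\mathrm{SL}_2(\mathbb F)$, write uniquely
$$\operatorname{tr}g_j=e(\theta_j/2)+e(-\theta_j/2),\qquad\theta_j\in[0,1]\cap2\mathbb Z_{(p)}.$$
Let $T\subset[0,1]^3$ be the tetrahedron
$$|\theta_1-\theta_2|\le\theta_3\le\min(\theta_1+\theta_2,\ 2-\theta_1-\theta_2).$$
Let $\phi:\mathbb R^3\to[0,1]^3$ replace each coordinate by its distance to $2\mathbb Z$, and put $\tau(\theta)=\phi(p\theta)$.

**Theorem 3.** *Let $q=p^f$.*

*(a) An irreducible triple in $\mathrm{SL}_2(\mathbb F)$ gives a cover with good reduction if and only if $\tau^i(\theta)\in T$ for all $i\ge0$.*

*(b) Up to conjugacy over $\mathbb F$, the number of irreducible triples with traces in $\mathbb F_q$ and good reduction is*
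$$G(q)=\begin{cases}\left(\dfrac{p^3+2p}{3}\right)^f-\left(\dfrac{p^2+p}{2}\right)^f-3\left(\dfrac{p+1}{2}\right)^f+2,&p\text{ odd},\\[2mm]4^f-3^f-1,&p=2.\end{cases}$$

*(c) The group $\mathrm{SL}_2(\mathbb F_q)$ is a quotient of the tame fundamental group of $\mathbb P^1_{\mathbb F}-\{0,1,\infty\}$ if and only if $q\notin\{2,3,5\}$.*

Since $\mathrm{PGL}_2(\mathbb F)=\mathrm{SL}_2(\mathbb F)/\{\pm1\}$, part (a) and fact (S2) below decide good reduction for all three-point covers with group $\mathrm{SL}_2(\mathbb F_q)$, $\mathrm{PSL}_2(\mathbb F_q)$ or $\mathrm{PGL}_2(\mathbb F_q)$. For triples over $\mathbb F_p$ with $p\ge5$, parts (a) and (b) are essentially in [BW].

**Corollary 4.** *Let $\xi,\eta$ be disjoint multisets of $n\ge2$ elements of $\mathbb Z_{(p)}/\mathbb Z$. Let $A,B$ be the companion matrices of $\prod_l(X-e(\xi_l))$ and $\prod_l(X-e(\eta_l))$. The cover given by $(A,A^{-1}B,B^{-1})$ has good reduction if and only if $p^i\xi$ and $p^i\eta$ interlace on $\mathbb R/\mathbb Z$ for all $i\ge0$.*

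**Corollary 5.** *Let $\mathbf g$ be a rigid triple over $\mathbb F$. Then $Y_{\mathbf g}$ has good reduction at every place of $\overline{\mathbb Q}$ above $p$ if and only if the $g_j$ have order prime to $p$ and the complex triple of the same type generates a finite group. In particular, for every power $q>5$ of $p$, every three-point $\mathrm{PSL}_2(\mathbb F_q)$-cover has bad reduction at some place above $p$.*

I do not compute the stable model when the reduction is bad.

### 1.4 Method and credit

We convert unitary tuples into stable bundles in characteristic $p$, and show that rigidity forces Frobenius to permute these bundles. Frobenius-periodic bundles then give covers, as in [Ka2, LS].

The principle that rigidity produces Frobenius structures appears in [Cr, EG2, KS]. Proposition 9 below adapts Katz's Euler characteristic argument [Ka3, Ch. 1], and it works for every $p$ and $n$. The pattern of tetrahedra in Theorem 3 is familiar from Han's work on syzygy gaps [Ha]. Frobenius-periodic bundles of rank two on Fermat curves were studied in [BrK, BiK].

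## 2. Preliminaries

We use two facts from Grothendieck's specialization theory [SGA1, XIII].

**(S1)** We have $\pi_1(U_R)\cong\pi_1^t(U_k)$. This also holds if $k$ is only separably closed. The map $\mathrm{sp}:\widehat\Pi\to\pi_1^t(U_k)$ is surjective and sends $\gamma_j$ to a generator of an inertia group at $x_j$. A cover has good reduction if and only if its monodromy factors through $\mathrm{sp}$.

**(S2)** Let $Y$ be a Galois cover with group $\Gamma$, and let $\Gamma_0$ be a normal subgroup of order prime to $p$. Then $Y$ has good reduction if and only if $Y/\Gamma_0$ does. This is the prime-to-$p$ specialization theorem, applied to the good model of $Y/\Gamma_0$.

The next lemma is standard [Ka3, SV].

**Lemma 6.** *Let $\mathbf g,\mathbf g'$ be tuples over an algebraically closed field, with $g_j$ conjugate to $g_j'$ for each $j$. If $\mathbf g$ is rigid, the two tuples are simultaneously conjugate.*

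*Proof.* For a finite-dimensional representation $M$ of $\Pi$, Scott's inequality [Sc] states
$$\sum_j\operatorname{codim}M^{\gamma_j}\ge\operatorname{codim}M^\Pi+\operatorname{codim}(M^*)^\Pi .$$
Take $M=\operatorname{Hom}(V,V')$, where $V,V'$ are the two representations. The left side is $2n^2-2$. So there is a nonzero $\Pi$-map $V\to V'$ or $V'\to V$. It is an isomorphism, because $V$ is irreducible and $\dim V=\dim V'$. ∎

**Lemma 7.** *Let $\mathbf g$ be an absolutely irreducible tuple over $\mathbb F_q$ with $g_j^N=1$, where $N\mid q-1$. Let $\Pi$ act on $\mathfrak g=M_n(\mathbb F_q)$ by conjugation.*

*(a) The following map has image $\mathfrak{sl}_n$:*
$$\delta:\bigoplus_j(1-\gamma_j)\mathfrak g\to\mathfrak g,\qquad(c_j)\mapsto\sum_j\gamma_1\cdots\gamma_{j-1}c_j .$$

*(b) The tuple $\mathbf g$ lifts to a tuple over $W(\mathbb F_q)\subset\mathbb C$ of the same type. This lift is irreducible over $\mathbb C$.*

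*Proof.* (a) The image lies in $\mathfrak{sl}_n$. A matrix $X$ is orthogonal to the image under the trace form exactly when $(\gamma_1\cdots\gamma_{j-1})^{-1}X$ is fixed by $\gamma_j$ for each $j$. By induction on $j$, this says that $X$ commutes with all $g_j$, so $X$ is scalar. Hence the image has dimension $n^2-1$.

(b) By diagonalizing, lift each $g_j$ to a matrix $\hat g_j$ with $\hat g_j^N=1$. Then $\prod\det\hat g_j$ is an $N$th root of unity congruent to $1$, so it equals $1$. We obtain a morphism of smooth $W(\mathbb F_q)$-schemes
$$\mathrm{GL}_n^r\to\mathrm{SL}_n,\qquad(u_j)\mapsto\prod_ju_j\hat g_ju_j^{-1}.$$
Modulo $p$, its differential at $(1,\dots,1)$ has the same image as $\delta$, so it is surjective. By Hensel's lemma there are $u_j\equiv1\pmod p$ for which the product is $1$. This gives the lift. By Burnside's theorem and Nakayama's lemma it generates the algebra $M_n(W(\mathbb F_q))$, so it is irreducible over $\mathbb C$. ∎

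## 3. Equivariant bundles

Fix $N\ge4$ prime to $p$. In this section all types satisfy $N\alpha=0$.

Let $H=(\mathbb Z/N)^r/\text{diagonal}$, and let $h_j\in H$ be the image of the $j$th basis vector. It has order $N$. By (S2), the map $\gamma_j\mapsto h_j$ defines a tame $H$-cover $\pi:Z\to\mathbb P^1_R$. Here $Z$ is smooth and projective over $R$, with geometrically connected fibres of genus at least $2$. Choose sections $z_j$ above $x_j$. On both fibres the stabilizer of $z_j$ is $\langle h_j\rangle$.

Let $\Delta$ and $\Delta_k$ be the quotients of $\Pi$ and $\pi_1^t(U_k)$ by the relations $\gamma_j^N=1$. They are extensions of $H$ by $\pi_1(Z(\mathbb C))$ and $\pi_1(Z_k)$ respectively. Their representations correspond to $H$-equivariant local systems on $Z(\mathbb C)$ and $Z_k$. Under this correspondence, the action of $\gamma_j$ is conjugate to that of $h_j$ on the stalk at $z_j$.

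An *$H$-bundle* is an $H$-equivariant vector bundle. Its *type* records the eigenvalues of $h_j$ on the fibre at $z_j$, as for tuples. For an $H$-bundle on $Z$, the type and the degree are the same on $Z_k$ and on $Z_{\mathbb C}$.

An $H$-bundle of degree $0$ is *semistable* if the underlying bundle is. It is *stable* if it is semistable and all its nonzero proper $H$-invariant subsheaves have negative degree.

**Proposition 8.** *The following are equivalent.*

1. *The type $\alpha$ is unitary.*
2. *$Z_{\mathbb C}$ carries a semistable $H$-bundle of degree $0$ and type $\alpha$.*
3. *$Z_k$ carries a semistable $H$-bundle of degree $0$ and type $\alpha$.*

*Proof.* The equivalence of 1 and 2 is a form of the Mehta–Seshadri theorem [MS]; we recall the argument. By Narasimhan–Seshadri [NS], $L\mapsto L\otimes\mathcal O$ is an equivalence from unitarizable local systems on $Z(\mathbb C)$ to polystable bundles of degree $0$. It therefore matches $H$-equivariant objects. By averaging, a representation of $\Delta$ is unitarizable if its restriction to $\pi_1(Z(\mathbb C))$ is. Finally, the socle filtration of a semistable $H$-bundle is $H$-invariant, and its associated graded bundle is polystable of the same type.

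*3 implies 2.* Since $|H|$ is invertible in $R$, the obstructions to lifting an $H$-bundle $E$ from $Z_k$ lie in $H^2(Z_k,\mathcal End\,E)^H=0$. By Grothendieck's existence theorem, $E$ lifts to an $H$-bundle on $Z$. Semistability is an open condition, so the geometric generic fibre is semistable.

*2 implies 3.* After enlarging $R$, the $H$-bundle is defined over $K$. Take a torsion-free coherent extension to $Z$, add its $H$-translates, and pass to the double dual. As $Z$ is a regular surface, this gives an $H$-bundle $\mathcal E$ on $Z$.

If $\mathcal E_k$ is not semistable, let $B$ be its maximal destabilizing subbundle, and replace $\mathcal E$ by the kernel of $\mathcal E\to\mathcal E_k/B$. Langton proved that this procedure ends with a semistable special fibre ([La]; see also [HL, Theorem 2.B.1]). Each $B$ is $H$-invariant by uniqueness, so every step preserves the $H$-structure. ∎

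Let $F$ be the absolute Frobenius of $Z_k$. It commutes with $H$. If $E$ is an $H$-bundle of type $\alpha$, then $F^*E$ is an $H$-bundle of type $p\alpha$. In general $F^*$ does not preserve semistability, and the next result is the key step.

**Proposition 9.** *Let $\alpha$ have index $2$. Let $E,E'$ be $H$-bundles of degree $0$ on $Z_k$. Suppose that $E$ is semistable of type $\alpha$ and $E'$ is stable of type $p\alpha$. Then $F^*E\cong E'$ as $H$-bundles.*

*Proof.* Write $\Omega=\Omega^1_{Z_k/k}$. Taking $H$-invariants is exact and commutes with duality of vector spaces, because $p\nmid|H|$.

*Step 1: both bundles have invariant connections.* The bundle $F^*E$ has its canonical connection, which is $H$-invariant. By Cartier descent [Ka1, Theorem 5.1], every coherent subsheaf preserved by this connection has the form $F^*E_1$ with $E_1\subset E$. Since $E$ is semistable,
$$\text{every subsheaf of }F^*E\text{ preserved by the connection has degree}\le0.\tag{2}$$

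The obstruction to a connection on $E'$ is its Atiyah class [At], which lies in $H^1(\mathcal End\,E'\otimes\Omega)^H$. This space is Serre dual to $H^0(\mathcal End\,E')^H$, which equals $k\cdot\mathrm{id}$ by stability. The pairing of the Atiyah class with the identity is the image of $\pm\deg E'$ in $k$, which is zero. So $E'$ has a connection, and averaging over $H$ makes it invariant.

*Step 2: an Euler characteristic.* Put $M=\mathcal Hom(F^*E,E')$, so that $M^\vee=\mathcal Hom(E',F^*E)$. Write $h^i(M)=\dim H^i(Z_k,M)^H$ and $\chi(M)=h^0(M)-h^1(M)$. Then $\chi(M)$ is the Euler characteristic of the rank $n^2$ bundle $(\pi_*M)^H$ on $\mathbb P^1_k$.

The pairing
$$(\pi_*M)^H\otimes(\pi_*M^\vee)^H\to\mathcal O_{\mathbb P^1}$$
is perfect away from the $x_j$. In a formal neighbourhood of $z_j$, choose a parameter $y$ and a basis of $M$ that are eigenvectors for $h_j$. Then $y^N$ is a parameter at $x_j$.

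A basis vector $v$ with nontrivial eigenvalue gives invariant generators $y^cv$ and $y^{N-c}v^\vee$, for some $0<c<N$. These pair to $y^N$. A basis vector with eigenvalue $1$ gives generators that pair to $1$. So the discriminant of the pairing vanishes at $x_j$ to order $\operatorname{codim}(M_{z_j})^{h_j}$.

Both $F^*E$ and $E'$ have type $p\alpha$, which has index $2$. Riemann–Roch on $\mathbb P^1$ therefore gives
$$\chi(M)+\chi(M^\vee)=2n^2-\sum_j\operatorname{codim}(M_{z_j})^{h_j}=2 .$$

*Step 3: a horizontal map.* The connections of Step 1 induce a $k$-linear map $H^0(M)^H\to H^0(M\otimes\Omega)^H$. By Serre duality, its kernel has dimension at least $h^0(M)-h^1(M^\vee)$. The corresponding kernel for $M^\vee$ has dimension at least $h^0(M^\vee)-h^1(M)$. By Step 2 these two bounds add up to $2$. So there is a nonzero horizontal $H$-equivariant map $u$ between $F^*E$ and $E'$, in one direction or the other.

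*Step 4: it is an isomorphism.* Suppose $u:F^*E\to E'$. By (2) its kernel has degree $\le0$, so its image has degree $\ge0$. By stability of $E'$ the map is surjective. The ranks are equal, so it is an isomorphism.

Suppose $u:E'\to F^*E$. By (2) its image has degree $\le0$, so its kernel has degree $\ge0$. By stability the kernel is zero. An injection between bundles of equal rank and degree is an isomorphism. ∎

## 4. Proof of Theorem 1

Whenever the $g_j$ have order prime to $p$, choose $N\ge4$ prime to $p$ with all $g_j^N=1$. Then choose $q=p^f$ such that $N\mid q-1$ and $\mathbf g$ is defined over $\mathbb F_q$. Raising all matrix entries to the power $p^i$ gives a tuple $\mathbf g^{(i)}$ of type $p^i\alpha$. It defines the same cover as $\mathbf g$, and it is rigid if $\mathbf g$ is.

**(a)** By (S1), the $g_j$ have order prime to $p$, and $\mathbf g^{(i)}$ comes from a representation of $\Delta_k$. Let $L$ be the corresponding equivariant $\mathbb F_q$-local system on $Z_k$. The $H$-bundle $L\otimes_{\mathbb F_q}\mathcal O$ has type $p^i\alpha$. It becomes trivial on a finite étale cover, so it is semistable of degree $0$. By Proposition 8, $p^i\alpha$ is unitary.

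**(b)** Suppose that $\mathbf g$ is rigid and satisfies (U). For each $i\in\mathbb Z/f$, Proposition 8 gives a semistable $H$-bundle $E_i$ on $Z_k$ of degree $0$ and type $p^i\alpha$.

We claim that $E_i$ is stable. Otherwise it is an extension of two nonzero semistable $H$-bundles of degree $0$. Their types are unitary by Proposition 8. Taking a direct sum, we get a reducible complex tuple of type $p^i\alpha$. But Lemma 7(b), applied to $\mathbf g^{(i)}$, gives a rigid complex tuple of this type. This contradicts Lemma 6.

Proposition 9 now gives $F^*E_i\cong E_{i+1}$ for every $i$. Composing, we get an $H$-equivariant isomorphism $(F^f)^*E_0\cong E_0$.

By [Ka2, Proposition 4.1.1], the functor $L\mapsto L\otimes_{\mathbb F_q}\mathcal O$ is an equivalence from étale $\mathbb F_q$-local systems on $Z_k$ to bundles $E$ equipped with an isomorphism $(F^f)^*E\cong E$. It commutes with pullback. Hence $E_0=L\otimes_{\mathbb F_q}\mathcal O$ for an $H$-equivariant local system $L$.

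This gives a representation $\rho':\Delta_k\to\mathrm{GL}_n(\mathbb F_q)$. Since $L_{z_j}\otimes k=(E_0)_{z_j}$ as representations of $\langle h_j\rangle$, the tuple $(\rho'(\mathrm{sp}\,\gamma_j))_j$ has type $\alpha$. By Lemma 6 it is conjugate to $\mathbf g$. So the monodromy of $Y_{\mathbf g}$ factors through $\mathrm{sp}$, and the reduction is good. The converse is (a).

**(c)** Let $A$ be the finite local ring. After an unramified extension of $A$ and an enlargement of $q$, its residue field is $\mathbb F_q$. The kernel of reduction is a $p$-group, so $\tilde g_j^N=1$. Thus $\tilde{\mathbf g}$ is a representation $\tilde\rho$ of $\Delta$. With $\mathfrak g$ as in Lemma 7, we need two vanishing statements.

First, $H^2(\Delta_k,\mathfrak g)=0$. Indeed, this group injects into $H^2(\pi_1(Z_k),\mathfrak g)$, and hence into $H^2_{\text{ét}}(Z_k,\mathfrak g)$. The last group vanishes because a proper curve over $k$ has $p$-cohomological dimension at most one [SGA4, X, §5].

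Second, $H^1(\Delta,\mathfrak g)=0$. A cocycle $c$ satisfies $c(\gamma_j)\in(1-\gamma_j)\mathfrak g$ because $p\nmid N$, and $(c(\gamma_j))_j$ lies in $\ker\delta$. By rigidity the source of $\delta$ has dimension $2n^2-2$. So Lemma 7(a) gives $\dim\ker\delta=n^2-1$. This is already the dimension of the space of coboundaries.

Now use induction on the length of $A$; length one is (b). Let $I$ be a minimal nonzero ideal. By induction, $\tilde\rho\bmod I$ factors through $\Delta_k$. By the first vanishing, it lifts to a representation $\rho':\Delta_k\to\mathrm{GL}_n(A)$. By the second, the two lifts $\tilde\rho$ and $\rho'\circ\mathrm{sp}$ are conjugate. So $\tilde\rho$ factors through $\mathrm{sp}$. ∎

## 5. Proof of Theorem 2

Put $n=s-2$ and $r=s-1$. Write the branch points as $x_1,\dots,x_r,\lambda$, with $x_1=0$, $x_2=1$ and $x_r=\infty$. The fibres of $M_{0,s}\to M_{0,r}$ are the curves $U$ of §1.1, with coordinate $\lambda$.

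**Step 1: the monodromy.** Consider the family of smooth projective curves
$$C:\quad z^m=(x-\lambda)^{a_s}\prod_{j=1}^n(x-x_j)^{a_j}.$$
Identify $\mu_m(R)$ with $\mu_m\subset\mathbb F_q^\times$ by reduction. Let $V\subset H^1(C,\mathbb F_q)$ be the space of $\mu_m$-equivariant homomorphisms $\pi_1(C)\to\mathbb F_q$.

An element of $\mathbb F_q\rtimes\mu_m$ outside $\mathbb F_q$ has order prime to $p$. So the covers parametrized by $H(\mathbf a)$ are étale over $C$. Since $\mathbb F_q$ is a simple $\mathbb F_p[\mu_m]$-module, the fibre of $H(\mathbf a)$ is $(V-\{0\})/\mu_m$, as in [Bo, §§2–3].

Let $\rho$ be the monodromy representation on $V$. A linear map that fixes every $\mu_m$-orbit is a scalar in $\mu_m$. So $\varpi(\mathbf a)$ is the cover defined by $\rho$ modulo these scalars.

Put $\zeta_j=\exp(2\pi\sqrt{-1}\,a_j/m)$ and $t=\zeta_s$. We use two classical facts about the corresponding eigenspace $V_{\mathbb C}\subset H^1(C,\mathbb C)$, which has dimension $n$.

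* Along $U$, its monodromy is the Pochhammer tuple $(B_1,\dots,B_n,(B_1\cdots B_n)^{-1})$; see [DR], and also [DM, Vö]. Here $B_j-1$ vanishes outside row $j$, and that row has entries
$$c_{jl}=t(\zeta_l-1)\ \ (l<j),\qquad c_{jj}=t\zeta_j-1,\qquad c_{jl}=\zeta_l-1\ \ (l>j).$$
* It carries an invariant Hermitian form whose signature, up to order, is $(\Sigma-1,\ s-1-\Sigma)$, where $\Sigma=\sum_j\langle a_j/m\rangle$ [DM, §2].

The opposite convention for eigenspaces replaces $\mathbf a$ by $-\mathbf a$, which does not change condition (1).

**Step 2: rigidity.** The following computation is valid both over $\mathbb C$ and over $\mathbb F$, since all $\zeta_j\ne1$ in both fields. Let $c=(c_{jl})$, let $c_+$ be its strictly upper triangular part, and let $P=B_1\cdots B_n$. Applying $B_n,\dots,B_1$ in turn to a vector shows that $(1-c_+)P=1-c_++c$. Therefore
$$(1-c_+)(P-1)=c,\qquad(1-c_+)(P-t)=\big(t(\zeta_l-1)\big)_{j,l}.$$
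So $P-t$ has rank one. Taking determinants, $P$ has the eigenvalue $t$ repeated $n-1$ times, and one further eigenvalue $t\zeta_1\cdots\zeta_n=\zeta_r^{-1}$. None of these is $1$, so $c$ is invertible.

A nonzero invariant subspace therefore contains a vector moved by some $B_j$, and so it contains the $j$th basis vector. The off-diagonal entries of $c$ are nonzero, so it contains every basis vector. Thus the tuple is irreducible.

Each of its $n+1$ entries is a scalar plus a matrix of rank one. Its index is therefore
$$(1-n)n^2+(n+1)\big((n-1)^2+1\big)=2 .$$

Since $p\nmid m$, the eigenspace in $H^1(C,W(\mathbb F_q))$ is an invariant lattice with reduction $V$. By the Brauer–Nesbitt theorem and irreducibility, $\rho|_\Pi$ is given by the reduction $\mathbf g$ of the Pochhammer tuple. We have shown that $\mathbf g$ is rigid.

**Step 3: (U) is equivalent to (1).** The entries of $\mathbf g$ are all semisimple exactly when $a_j+a_s\ne m$ for all $j\le r$. If $a_j+a_s=m$ for some $j$, then (U) fails. In that case $\Sigma-1$ is a sum of $s-2$ numbers in $(0,1)$, so (1) fails too.

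Otherwise, let $\alpha$ be the type of $\mathbf g$. Then $p^i\alpha$ is the type of the complex Pochhammer tuple for $p^i\mathbf a$. By Lemma 6, $p^i\alpha$ is unitary if and only if that tuple preserves a definite Hermitian form. By irreducibility, the invariant Hermitian form is unique up to a real scalar. The signature formula now gives exactly (1).

By Theorem 1(b), for any $R$-point of $M_{0,r}$, the representation $\rho|_\Pi$ factors through $\mathrm{sp}$ if and only if (1) holds.

**Step 4: the whole base.** Suppose $\varpi(\mathbf a)$ has good reduction. Restrict it to the fibre $U$ over an $R$-point of $M_{0,r}$. By (S2) and Step 3, condition (1) holds.

Conversely, assume (1). The local system $V$ is defined on $M_{0,s}$ over $W(\mathbb F)[1/p]$. Let $S$ be the completed strict henselization of the local ring of $M_{0,r}/W(\mathbb F)$ at the generic point of its special fibre. It has uniformizer $p$ and a countable separably closed residue field $\kappa$. Let $Q$ be its fraction field.

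Apply Step 3 to a complete discrete valuation ring over $S$ with residue field $\overline\kappa$. By (S1), the restriction of $\rho$ to $\pi_1(U_{\overline Q})$ comes from a representation $\rho_0$ of $\pi_1^t(U_{\overline\kappa})=\pi_1(U_S)$.

Regard $\rho$ and $\rho_0$ as representations of $\pi_1(U_Q)$. They agree on the normal subgroup $\pi_1(U_{\overline Q})$, where they are absolutely irreducible. By Schur's lemma they differ by a character $\operatorname{Gal}(\overline Q/Q)\to\mathbb F_q^\times$. This character becomes trivial over $Q(p^{1/(q-1)})$.

So over $W(\mathbb F)[p^{1/(q-1)}]$, the local system $V$ is unramified at the generic point of the special fibre of $M_{0,s}$. By Zariski–Nagata purity it extends to the whole integral model. Hence $H(\mathbf a)$ and its Galois closure extend to finite étale covers. ∎

## 6. Three-point covers

### Proof of Theorem 3(a)

We use the classical description of $\mathrm{SL}_2$-triples by their traces $t_j=\operatorname{tr}g_j$. A triple is reducible if and only if
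$$t_1^2+t_2^2+t_3^2-t_1t_2t_3=4 .$$
Every other point of $\mathbb F^3$ comes from a unique conjugacy class of irreducible triples. The displayed equation says that $\pm\theta_1\pm\theta_2\pm\theta_3\in2\mathbb Z$ for some choice of signs. On $[0,1]^3$ this condition defines $\partial T$. In particular $\tau(\partial T)\subset\partial T$.

An irreducible triple has no scalar entry. Its index is $-4+6=2$, so it is rigid.

The product of two elements of $\mathrm{SU}(2)$ with eigenvalue angles $\pm\pi\theta_1$ and $\pm\pi\theta_2$ has half-trace
$$\cos\pi\theta_1\cos\pi\theta_2-c\sin\pi\theta_1\sin\pi\theta_2,$$
and $c$ takes every value in $[-1,1]$. So the type $(\{\pm\theta_j/2\})_j$ is unitary if and only if $\theta\in T$. Multiplying the type by $p$ replaces $\theta$ by $\tau(\theta)$.

Finally, if the triple is irreducible and $\theta\in T$, then $\theta$ lies in the interior $T^\circ$. So $0<\theta_j<1$, and each $g_j$ has distinct eigenvalues and hence order prime to $p$. Thus the stated condition is (U), and Theorem 1(b) applies. ∎

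### Proof of Theorem 3(b)

The traces lie in $\mathbb F_q$ if and only if $\tau^f(\theta)=\theta$. Every real fixed point of $\tau^f$ has coordinates in $\frac2{q\pm1}\mathbb Z\subset2\mathbb Z_{(p)}$. So $G(q)$ is the number of fixed points of $\tau^f$ whose $\tau$-orbit lies in $T^\circ$.

**Coding by words.** The vertices of $T$ are
$$v_0=(0,0,0),\quad v_1=(0,1,1),\quad v_2=(1,0,1),\quad v_3=(1,1,0).$$
They span a lattice $\Lambda$ and represent the Klein four-group $\Lambda/2\mathbb Z^3$. The set $\phi^{-1}(T)$ is the union of the tetrahedra $v+T$ and $v-T$ for $v\in\Lambda$. There is one in each unit cube, and $\phi$ maps each isometrically onto $T$.

Let $b_0,\dots,b_3$ be barycentric coordinates on $T$. It follows that $T\cap\tau^{-1}(T^\circ)$ is the disjoint union of the interiors of the following cells, indexed by $d\in\mathbb Z_{\ge0}^4$:

* the *upright* cells $\{pb_l\ge d_l\text{ for all }l\}$, with $\sum d_l=p-1$;
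* the *inverted* cells $\{pb_l\le d_l+1\text{ for all }l\}$, with $\sum d_l=p-3$.

The number of cells is $\nu=\binom{p+2}3+\binom p3=(p^3+2p)/3$. Each cell gives an inverse branch $T\to T$ of $\tau$, which is a contraction.

So each word of $f$ branches has a unique fixed point, and its orbit lies in $T$. Since $\tau(\partial T)\subset\partial T$, this periodic orbit lies entirely in $T^\circ$ or entirely in $\partial T$. Each point counted by $G(q)$ comes from exactly one word. Thus $G(q)=\nu^f-\beta$, where $\beta$ is the number of words whose fixed point lies on $\partial T$.

**Boundary words.** An inverted cell meets $\partial T$ only in vertices of the cell, and it contains no vertex of $T$. The map $\tau$ sends the vertices of the cell into the set of vertices of $T$, and it preserves that set. So the vertices of an inverted cell are not periodic. Hence $\beta$ counts only words in upright cells.

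On an upright cell, $\tau$ is the map $b\mapsto pb-d$ followed by a permutation of the coordinates. By induction, the words of $f$ upright branches correspond bijectively, through their images, to the tetrahedra $\{qb_l\ge D_l\text{ for all }l\}$ with $D$ *admissible*. This means that $D\in\mathbb Z_{\ge0}^4$, that $\sum D_l=q-1$, and that this addition has no carries in base $p$.

Let $\sigma$ be the permutation of $\{0,1,2,3\}$ given by translation by $w=\sum D_lv_l$ in $\Lambda/2\mathbb Z^3$. Since
$$q\theta=\sum_l(qb_l-D_l)(v_l+w),$$
the fixed point satisfies $qb_l-D_l=b_{\sigma(l)}$. As $\sigma^2=1$, we get $(q^2-1)b_l=qD_l+D_{\sigma(l)}$. So $\beta$ is the number of admissible $D$ such that $D_l=D_{\sigma(l)}=0$ for some $l$.

**The case of odd $p$.** Here $\sigma=1$ if and only if all $D_l$ have the same parity. In that case we must count the $D$ with all entries even and some entry zero. Let $A_j$ be the number of carry-free $j$-tuples of even nonnegative integers with sum $q-1$. Then
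$$A_1=1,\qquad A_2=\frac{q+1}2,\qquad A_3=\frac14\left[\Big(\frac{p^2+p}2\Big)^f+3\Big(\frac{p+1}2\Big)^f\right].$$
The last formula follows by averaging over the four parity characters. Each sum factors over the digits, and $\sum_{d=0}^{p-1}(-1)^d(p-d)=(p+1)/2$. By inclusion–exclusion, the contribution to $\beta$ is $4A_3-6A_2+4A_1$.

If $\sigma\ne1$, exactly two entries are odd and $\sigma$ interchanges their indices. The other two entries must then vanish, which gives $6(q-1)/2$ possibilities. Altogether $\beta=4A_3-2$, as required.

**The case $p=2$.** Exactly one entry $D_l$ is odd, and $w\equiv v_l$. If $l=0$, the condition is $D_1D_2D_3=0$. This gives $3\cdot3^{f-1}-3\cdot2^{f-1}+1$ possibilities. If $l\ne0$, the two entries other than $D_0$ and $D_l$ must vanish. Over the three choices of $l$, this gives $3\cdot2^{f-1}$ possibilities. So $\beta=3^f+1$. ∎

### Proof of Theorem 3(c)

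By (S1), a tame quotient is generated by three elements of order prime to $p$ with product $1$. For $q=2,3$, the elements of order prime to $p$ generate a proper subgroup of $\mathrm{SL}_2(\mathbb F_q)$. For $q=5$, they have order at most $3$ in $\mathrm{PSL}_2(\mathbb F_5)$, and triangle groups with all orders at most $3$ are solvable. This excludes $q=2,3,5$.

For the remaining $q$ we use Dickson's classification [Hu, II.8.27]. An irreducible triple is conjugate into $\mathrm{SL}_2$ of the field generated by its three traces.

Let $p=2$ and $f\ge2$. Then
$$G(2^f)>\sum_{d\mid f,\ d<f}G(2^d).$$
Indeed, the right side is $0$ for $f\le3$, and it is less than $2^{f+1}<G(2^f)$ for $f\ge4$. So some irreducible triple with good reduction has trace field exactly $\mathbb F_q$. By Dickson, it generates a dihedral group or a conjugate of $\mathrm{SL}_2(\mathbb F_q)$. A dihedral group is not generated by elements of odd order, so it is the latter.

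Let $q\ge7$ be odd. Take
$$\theta=\tfrac2{q+1}(1,1,1)\quad\text{if }q\ne9,\qquad\theta=(\tfrac14,\tfrac15,\tfrac15)\quad\text{if }q=9 .$$
In both cases $\tau^f(\theta)=\theta$ and the orbit lies in $T^\circ$. In the first case this holds because $2p^i/(q+1)<2/3$ for $i<f$. In the second, $\tau(\theta)=(\frac34,\frac35,\frac35)$. So we obtain an irreducible triple in $\mathrm{SL}_2(\mathbb F_q)$ with good reduction.

If its image in $\mathrm{PSL}_2(\mathbb F_q)$ were proper, it would be dihedral, one of $A_4,S_4,A_5$, or contained in a group $\mathrm{PGL}_2(\mathbb F_{q_0})$ with $q_0\le\sqrt q$. The projective order of $g_j$ is the denominator of $\theta_j$. All three orders exceed $2$, which excludes the dihedral case. The other cases are excluded as follows.

* For $q\ge11$, the order $(q+1)/2$ is prime to $p$ and exceeds both $5$ and $\sqrt q+1$.
* For $q=9$, no proper subgroup of $\mathrm{PSL}_2(\mathbb F_9)\cong A_6$ has elements of both orders $4$ and $5$.
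* For $q=7$, the only candidate is $S_4$, where three elements of order $4$ cannot have product $1$.

So the image is $\mathrm{PSL}_2(\mathbb F_q)$. The group generated has even order, so it contains $-1$, the only involution of $\mathrm{SL}_2(\mathbb F_q)$. It is therefore $\mathrm{SL}_2(\mathbb F_q)$. ∎

### Proof of Corollary 4

The matrix $A-B$ has rank one. If there were a nonzero proper invariant subspace, then $A$ and $B$ would agree on it or on the quotient by it. This is impossible, since they have no common eigenvalue. The index is $-n^2+2n+(n-1)^2+1=2$. So the triple is rigid, and so is the complex triple defined by the same formulas.

The entries are semisimple exactly when the $\xi_l$ are distinct, the $\eta_l$ are distinct, and $\sum\xi_l\ne\sum\eta_l$ in $\mathbb R/\mathbb Z$. Both (U) and interlacing imply these conditions, so we may assume them.

By Lemma 6, $p^i\alpha$ is then unitary if and only if the complex triple with parameters $(p^i\xi,p^i\eta)$ preserves a definite Hermitian form. By Beukers and Heckman [BH, Corollary 4.7], this holds if and only if these parameters interlace. Now apply Theorem 1(b). ∎

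### Proof of Corollary 5

By Theorem 1(a) we may assume that $g_j^N=1$ with $p\nmid N$. By Lemmas 6 and 7 there is a complex triple $\tilde{\mathbf g}$ of type $\alpha$, unique up to conjugacy. It is rigid, and its group surjects onto that of $\mathbf g$.

As the isomorphism $\overline K\cong\mathbb C$ varies, we obtain all places of $\overline{\mathbb Q}$ above $p$. The type of $\mathbf g$ then runs through all $u\alpha$ with $u\in(\mathbb Z/N)^\times$. By Theorem 1(b) and Lemma 6, the reduction is good at all these places if and only if every Galois conjugate of $\tilde{\mathbf g}$ is unitarizable.

This holds if $\tilde{\mathbf g}$ generates a finite group. For the converse, a rigid complex tuple with entries of finite order is conjugate into $\mathrm{GL}_n$ of the ring of integers of a number field ([Ka3, Ch. 8], [EG1, Theorem 1.1]). A subgroup of this group that is bounded at every archimedean place is finite.

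For the last assertion, lift a generating triple of $\mathrm{PSL}_2(\mathbb F_q)$ to $\mathrm{SL}_2(\mathbb F_q)$ and use (S2). The only nonabelian composition factor of a finite subgroup of $\mathrm{GL}_2(\mathbb C)$ is $A_5$. So for $q>5$ the group generated by $\tilde{\mathbf g}$ is infinite. ∎
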